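\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\newtheorem{define}{Definition}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\divergence}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PL}{\mathbb{P}_{L}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\uin}{u^{\mathrm{in}}}
\allowdisplaybreaks

\begin{document}
\title[Singular Navier-Stokes equations with Lions' exponent]{Global solutions of the Navier-Stokes equations with Lions' exponent forced by derivatives of space-time white noise}
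\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Navier-Stokes equations on $\T^{d}$, $d\in\{2,3\}$, with Lions' exponent, forced by $\theta$ spatial derivatives of space-time white noise. For every $\theta<1$ we prove global well-posedness without counterterms, bounds that are uniform in time, and existence and uniqueness of the invariant measure. In three dimensions this extends a theorem of Yamazaki (2025) for $\theta=0$. In two dimensions it covers the entire subcritical regime. The proof averages effective equations for the small scales over Lagrangian trajectories of the solution.
\end{abstract}

\maketitle

\section{Introduction}\label{Section 1}

\subsection{Motivation from physics}
\hfill\\ Landau and Lifshitz \cite{LL57} modeled thermal agitation in a fluid by the divergence of a space-time white noise (STWN), and Forster, Nelson, and Stephen \cite{FNS77} studied forces with other power spectra. Under such forces the kinetic energy is infinite at every positive time, so the basic estimate of the deterministic theory is lost. Yamazaki \cite{Y25} nevertheless obtained global solutions of the three-dimensional (3D) equations with Lions' exponent forced by the STWN itself. The purpose of this manuscript is to treat every force between the STWN and that of Landau and Lifshitz, the latter excluded. There are three main difficulties.
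\begin{enumerate}[label=(\roman*)]
\item Sweeping: a large velocity transports the small scales faster than they are dissipated (Remark \ref{Remark sweeping}).
\item Reynolds stress: the stress exerted by the small scales requires an expansion whose order is unbounded as the force becomes rougher (Remark \ref{Remark stress}).
\item Criticality: a bound on the energy does not bound the local existence time from below (Remark \ref{Remark criticality}).
\end{enumerate}

\subsection{Introduction of the main equations}
\hfill\\ Let $d\in\{2,3\}$, $\T^{d}\triangleq\R^{d}/\mathbb{Z}^{d}$, $\nu>0$, $\Lambda\triangleq(-\Delta)^{1/2}$, and
\[
m\triangleq 1+\tfrac d2,\qquad \cL\triangleq\partial_{t}+\nu\Lambda^{m},\qquad P_{t}\triangleq e^{-\nu t\Lambda^{m}},\qquad B(u,v)\triangleq\PL(u\cdot\nabla v),
\]
where $\PL$ is the Leray projection onto mean-zero, divergence-free fields. We write $\cC^{\gamma}\triangleq B^{\gamma}_{\infty,\infty}$, and $\cX_{\beta}$ for the closure in $\cC^{-\beta}$ of the smooth, mean-zero, divergence-free fields. A \emph{symbol of order} $\theta$ is a real, even function $q$ that is smooth on $\{|n|\geq1\}\subset\R^{d}$ and satisfies there
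\begin{equation}\label{symbol}
|\partial^{j}q(n)|\leq C_{j}|n|^{\theta-|j|}\quad\text{for all multi-indices }j.
\end{equation}
Given an $\R^{d}$-valued STWN $\xi$, we consider
\begin{equation}\label{NS}
\cL u+B(u,u)=\xi_{q}\triangleq q(D)\PL\xi,\qquad u(0)=\uin .
\end{equation}
The main example is $q(D)=\Lambda^{\theta}$. The solution of the linear equation then has any regularity below $-(\theta+\frac m2-1)$, while the critical regularity is $-\frac d2$.

If $\uin$ is smooth and $q$ has compact support, then \eqref{NS} has a unique global solution that is smooth in space, by the argument of Lions \cite{L69}. For an even $\rho\in C_{c}^{\infty}(\R^{d})$ with $\rho(0)=1$, we denote by $u^{\varepsilon}$ the solution with symbol $q\rho(\varepsilon\,\cdot)$ and initial data $\rho(\varepsilon D)\uin$. As usual for singular equations, the solution of \eqref{NS} means the limit of $u^{\varepsilon}$.

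\subsection{Review of relevant results}
\hfill\\ For $d=2$ and $q=1$, Da Prato and Debussche \cite{DD02} obtained global solutions from an explicit Gaussian invariant measure. Hairer and Rosati \cite{HR24} gave a proof by energy estimates that allows perturbations of the STWN. Hairer and Zhao \cite{HZ25} proved uniform bounds and exponential mixing for $\theta=0$ when the noise is weak at high frequencies, and left open whether an invariant measure exists for strong noise \cite[Remark 1.4]{HZ25}. For $d=2$ and $0\leq\theta<\frac13$, L\"u and Zhu \cite{LZ24} constructed infinitely many stationary weak solutions by convex integration. They point out that the method of \cite{HR24} seems difficult to use when $\theta>0$.

For $d=3$, Yamazaki \cite[Theorem 2.2]{Y25} proved that the solution of \eqref{NS} with $q=1$ is global when $\uin\in\cC^{-1+\kappa}$, $\kappa>0$. With $-\Delta$ in place of $\Lambda^{5/2}$, local solutions are due to Zhu and Zhu \cite{ZZ15}, and non-unique global ones to Hofmanov\'a, Zhu, and Zhu \cite{HZZ23}. For singular Burgers' equations in one dimension we refer to \cite{Y25b} and to the recent estimates of Ji \cite{J26}. We know of no earlier global well-posedness result for \eqref{NS} with $\theta>0$ in either dimension.

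\subsection{Program of \cite{HR24} and \cite{Y25}}
\hfill\\ Both works subtract the linear solution $X$ and a paraproduct at frequencies above a cutoff $\lambda$, and estimate the remainder $w$ in $L^{2}$. The cutoff is a power of $\|w\|_{L^{2}}$. The growth rate of the energy is the renormalization constant of the Anderson Hamiltonian with potential $\nabla X$, cut off at $\lambda$. For $\theta=0$ this constant is of order $\ln\lambda$, which just excludes blow-up. For $\theta>0$ it is of order $\lambda^{2\theta}$, and the estimate does not close.

\section{Main results and ideas of their proofs}\label{Section 2}

\subsection{Statement of main results}
\hfill\\ Throughout, $\theta\in[0,1)$ and
\begin{equation}\label{range}
\theta+\tfrac m2-1<\beta<\tfrac m2 .
\end{equation}
Thus $\theta<\beta<1$ if $d=2$, and $\theta+\frac14<\beta<\frac54$ if $d=3$.

\begin{theorem}\label{Theorem 1}
Let $d\in\{2,3\}$, let $q$ be a symbol of order $\theta\in[0,1)$, and assume \eqref{range}. For every $\uin\in\cX_{\beta}$ there is an adapted process $u$ with paths in $C([0,\infty);\cX_{\beta})$ such that
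\[
u^{\varepsilon}\to u\quad\text{in probability in }C([0,T];\cX_{\beta})\text{ as }\varepsilon\to0,\quad\text{for every }T>0 .
\]
The limit does not depend on $\rho$ and is continuous in probability with respect to $\uin$. It defines a Feller Markov semigroup $(\mathcal P_{t})_{t\geq0}$ on $\cX_{\beta}$.
\end{theorem}

\begin{theorem}\label{Theorem 2}
In the setting of Theorem \ref{Theorem 1}, define
\[
\mathcal E(t)\triangleq\|u\|_{L^{\infty}(t,t+1;H^{-2})}+\|u\|_{L^{2}(t,t+1;\cC^{-\beta})}.
\]
\begin{enumerate}[label=(\arabic*)]
\item There are constants $c,C,C_{M}>0$, independent of $\uin$, such that
\begin{equation}\label{uniform}
\E\Big[\big(\mathcal E(t)-Ce^{-ct}\|u\|_{L^{\infty}(0,1;H^{-2})}\big)_{+}^{M}\Big]\leq C_{M}\qquad\forall\,t\geq1,\ M\geq1 .
\end{equation}
\item An invariant probability measure exists. Under any such measure, $\|u\|_{H^{-2}}$ has all moments and $\|u\|_{\cC^{-\beta}}$ has a second moment.
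\item If $|q(n)|\geq C^{-1}|n|^{-C}$ on $2\pi\mathbb Z^{d}\setminus\{0\}$ for some $C>0$, as is the case for $\Lambda^{\theta}$, then $\mathcal P_{1}$ is strong Feller and the invariant measure is unique.
\end{enumerate}
\end{theorem}

\begin{remark}[Scope]
For $d=2$, $\theta<1$ is the whole subcritical range. For $d=3$, the force of \cite{Y25} is improved from $\theta=0$ to all $\theta<1$, and the initial data from $\cC^{-1+\kappa}$ to $\cC^{-\frac54+\kappa}$. The exponent $\frac54$ is the one at which the deterministic equation shows norm inflation \cite{CD14}. When $q=1$, the maximal mild solution of \cite{Y25} is, on its interval of existence, the limit of the same approximations minus $X$. Neither theorem requires the noise to be small.

We do not treat $d=3$ with $1\leq\theta<\frac54$, which is still locally subcritical. There the sum $\sum_{l}2^{(2\theta-2)l}$ behind Lemma \ref{Lemma sizes}, an eddy viscosity, diverges, and we expect that a counterterm $C_{\varepsilon}\Delta u$ is needed. Unlike in \cite{Y25}, our null sets depend on $\uin$, and we do not revisit the $L^{2}$ data of \cite[Theorem 2.3]{Y25}. Unlike \cite{HZ25}, we need a smooth symbol and obtain no mixing rate.
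\end{remark}

\subsection{Difficulties and new ideas}
\hfill\\ The next three remarks are informal.

\begin{remark}[Sweeping]\label{Remark sweeping}
The dangerous term is the transport of the rough part of $u$ by the large part. Since the noise is white in time, it keeps its law when it is observed from any adapted moving frame. We therefore build the rough part at frequency $2^{k}$ in the frame of each trajectory of the lower frequencies of the large part, and average over all trajectories. Incompressibility makes this average an exact partition of unity. Only differences of frame velocities enter the errors. Hence the errors are linear in the \emph{gradient} of the large part, with a small coefficient, and the dissipation absorbs them. This construction (Proposition \ref{Proposition decomposition}) is the main novelty. Related ideas are the parametrized models of Otto and Weber \cite{OW19}, the data-dependent stochastic objects of Bringmann and Cao \cite{BC24}, and Vasseur's use of frames along mollified flows \cite{V10}. We compare trajectories as Crippa and De Lellis do \cite{CD08}.
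\end{remark}

\begin{remark}[Reynolds stress]\label{Remark stress}
We use an effective stress that is defined scale by scale. This is a discrete version of the renormalization group approach of Kupiainen \cite{K16} and Duch \cite{D21}, which was used for global $\Phi^{4}$ bounds in \cite{DGR23}. Power counting allows two divergences when $\theta<1$. The first is a constant, which the operator $\divergence$ removes, and the second vanishes by reflection symmetry. We give a self-contained proof in Section \ref{Section 6}.
\end{remark}

\begin{remark}[Criticality]\label{Remark criticality}
As in \cite{HR24,Y25}, we follow the $L^{2}$-estimate by a higher-order one. We then obtain convergence without estimating differences: we make the equation depend holomorphically on a parameter and apply the Schwarz lemma.
\end{remark}

Section \ref{Section 3} contains preliminaries. We prove Theorem \ref{Theorem 1} in Section \ref{Section 4}, Theorem \ref{Theorem 2} in Section \ref{Section 5}, and the stochastic estimates of Proposition \ref{Proposition stress} in Section \ref{Section 6}.

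\section{Preliminaries}\label{Section 3}

\subsection{Further notations and assumptions}
\hfill\\ By \eqref{range} we can fix $\bar\theta\in(\theta,1)$ and $\delta\in(0,\frac1{20})$ such that
\begin{equation}\label{parameters}
\alpha\triangleq\bar\theta+\tfrac m2-1\quad\text{satisfies}\quad\alpha+10\delta\leq\beta\leq\tfrac m2-10\delta .
\end{equation}
We set
\[
\sigma\triangleq\tfrac d2=m-1\geq\tfrac m2,\quad s\triangleq\sigma-\alpha,\quad N\triangleq\lceil 6/\delta\rceil,\quad\lambda_{k}\triangleq2^{k},\quad\tau_{k}\triangleq\lambda_{k}^{\delta-m},\quad t_{k}\triangleq\lambda_{k}^{-15}.
\]
Let $\cQ$ be the set of compactly supported symbols of order $\bar\theta$ with a fixed, sufficiently large sequence of constants in \eqref{symbol}. Unless stated otherwise, $q\in\cQ$ from now on, and implicit constants are uniform over $\cQ$. They may depend on a fixed time $T\geq1$. We write $L^{p}E\triangleq L^{p}(0,T;E)$, $\|\cdot\|_{\infty}$ for the space-time supremum, and $\langle x\rangle\triangleq1+|x|$. All fields are zero at negative times, and $\cL^{-1}$ has zero initial data.

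Let $S_{k}$ be the Littlewood-Paley cutoff with a radial symbol that equals $1$ for $|n|\leq\lambda_{k}$ and $0$ for $|n|\geq2\lambda_{k}$. We put
\[
\Delta_{k}\triangleq S_{k}-S_{k-1},\qquad\Pi_{k}\triangleq S_{k+2},\qquad\mathsf D_{k}\triangleq\Delta_{k}\PL\divergence\qquad(k\geq1).
\]
We use Bernstein's inequalities, the bound $\|P_{t}\Delta_{k}f\|_{L^{\infty}}\lesssim e^{-c_{0}\lambda_{k}^{m}t}\|\Delta_{k}f\|_{L^{\infty}}$, and the product estimate $\|fg\|_{H^{2\gamma-\sigma}}\lesssim\|f\|_{H^{\gamma}}\|g\|_{H^{\gamma}}$ for $0<\gamma<\sigma$ (see \cite[Chapter 2]{BCD11}).

\subsection{The effective stress}
\hfill\\ For a continuous path $V\colon[0,T]\to\R^{d}$, let $\cL_{V}\triangleq\cL+V(t)\cdot\nabla$ and
\[
X_{k}\triangleq\cL_{V}^{-1}\Delta_{k}\xi_{q},\qquad G_{k}\triangleq-\cL_{V}^{-1}\mathsf D_{k},\qquad X_{>k}\triangleq\sum_{l>k}X_{l},\qquad G_{>k}\triangleq\sum_{l>k}G_{l}.
\]
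These are defined pathwise, because only finitely many modes are forced. Uniformly in $V$, the operator $G_{k}$ has norm $\lesssim\lambda_{k}^{-\sigma}$ on $L^{\infty}L^{\infty}$ and on $L^{1}L^{\infty}$, and norm $\lesssim\lambda_{k}$ from $L^{1}L^{\infty}$ to $L^{\infty}L^{\infty}$.

Given a continuous field $\phi$, solve $w=\phi+X_{>k}+G_{>k}(w\otimes w)$ as a formal power series in $(\xi,\phi)$, and set $\hat F_{k}(\phi)\triangleq w\otimes w$. Define
\[
\mathbf F_{k}(\phi)\triangleq\Pi_{k}\hat F_{k}(\Pi_{k}\phi),\qquad\boldsymbol\psi_{k}(\phi)\triangleq X_{k}+G_{k}\mathbf F_{k-1}(\phi).
\]
In the equation at level $k-1$, group the terms $X_{k}+G_{k}(w\otimes w)$ with the input. Since $G_{k}\Pi_{k-1}=G_{k}$ and $\Pi_{k}\Pi_{k-1}=\Pi_{k-1}$, this gives
\begin{equation}\label{recursion}
\mathbf F_{k-1}(\phi)=\Pi_{k-1}\mathbf F_{k}\big(\Pi_{k-1}\phi+\boldsymbol\psi_{k}(\phi)\big).
\end{equation}
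Let $F_{k}$ be the sum of the terms of $\mathbf F_{k}$ of total degree at most $N$, and put
\[
\psi_{k}(\phi)\triangleq X_{k}+G_{k}F_{k-1}(\phi),\qquad A_{k}\triangleq F_{k}(0),\qquad Z_{k}(t)\triangleq\int_{0}^{t}S_{k}(\xi_{q}-\PL\divergence A_{k}).
\]
Then $A_{k}=\sum_{l>k}A_{k,l}$, a finite sum, where $A_{k,l}$ is the truncation of $\Pi_{k}(\hat F_{l-1}(0)-\hat F_{l}(0))$. All these objects are causal. We mark their dependence on $V$ by a superscript when needed, and write $\partial_{V}(\cdot)[h]$ for the derivative in the direction of a path $h$. For $k$ so large that $X_{>k}=0$, and $\|\phi\|_{\infty}\lesssim\lambda_{k}^{\sigma}$, we have uniformly in $V$
\begin{equation}\label{large k}
F_{k}^{V}(\phi)=\Pi_{k}(\Pi_{k}\phi\otimes\Pi_{k}\phi)+O(\lambda_{k}^{-\sigma}\|\phi\|_{\infty}^{3}).
\end{equation}

\begin{define}
A family of non-negative processes $\eta_{k}(t)$ that are measurable functions of $\xi$ is \emph{negligible} if $\E\|\eta_{k}\|_{L^{2}(0,T)}^{2}\lesssim_{M}\lambda_{k}^{-M}$ for all $M$. We denote by $\mu_{k}$ a deterministic probability measure on $[0,\tau_{k}]\times\R^{d}$ with $\int\langle\lambda_{k}x\rangle^{M}d\mu_{k}\lesssim_{M}1$ for all $M$, and by $\bar\mu_{k}$ a deterministic probability measure on $[0,\tau_{k}]$. These measures may change from one inequality to the next.
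\end{define}

\begin{proposition}\label{Proposition stress}
Let $V=0$. There is a negligible family $\eta_{k}$, with $\|\eta_{k}\|_{L^{2}}\lesssim\eta_{k}(t)$ for all $t$, such that almost surely the following holds for almost every $t$ and all $x$. For all $k<l$, all $U\in[\lambda_{k}^{\beta},4\lambda_{k}^{\sigma-\delta}]$, all $\phi,\phi'$ with $\|\phi\|_{\infty},\|\phi'\|_{\infty}\leq U$, and all $h$,
\begin{gather}
|F_{k}(\phi)-A_{k}|\lesssim U^{2}+\eta_{k},\qquad|A_{k,l}|\lesssim\lambda_{l}^{2\beta}+\eta_{l},\label{F bound}\\
\|\psi_{k}(\phi)\|_{\infty}\lesssim\lambda_{k}^{\beta-\delta}+\lambda_{k}^{-\sigma}U^{2}+\|\eta_{k}\|_{L^{2}},\qquad\|Z_{k}\|_{C^{1/3}_{t}C^{1}_{x}}\lesssim\lambda_{k}^{4}+\|\eta_{k}\|_{L^{2}},\label{psi bound}\\
|\Pi_{k-1}F_{k}(\phi')-F_{k-1}(\phi)|\lesssim U\,\mu_{k}*|\phi'-\Pi_{k-1}\phi-\psi_{k}(\phi)|+\lambda_{k}^{-3}+\eta_{k},\label{consistency}
\end{gather}
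and
\begin{equation}\label{V derivative}
\begin{aligned}
|\partial_{V}\psi_{k}(\phi)[h]|&\lesssim\lambda_{k}^{-\sigma}U\,\bar\mu_{k}*|h|+\eta_{k}\|h\|_{\infty},\\
|\partial_{V}(F_{k}(\phi)-A_{k})[h]|&\lesssim\lambda_{k}^{-\sigma}U^{2}\,\bar\mu_{k}*|h|+\eta_{k}\|h\|_{\infty},\\
|\partial_{V}A_{k,l}[h]|&\lesssim\lambda_{k}\lambda_{l}^{2\beta-m}\,\bar\mu_{l}*|h|+\eta_{l}\|h\|_{\infty}.
\end{aligned}
\end{equation}
Given $q,q'\in\cQ$, one family $\eta_{k}$ serves for all complex symbols $q+\zeta q'$ with $|\zeta|\leq1$ and all complex $\phi,\phi'$.
\end{proposition}

\begin{lemma}\label{Lemma frames}
Let $V$ be continuous and adapted, and let $\dot\gamma=V$ with $\gamma(0)$ deterministic. Then Proposition \ref{Proposition stress} holds at $V$, with a family $\eta_{k}^{V}$ that has the same law as $\eta_{k}$. The convolution in \eqref{consistency} is then taken in the coordinates $(t,x-\gamma(t))$.
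\end{lemma}

\begin{proof}
The noise $\xi^{V}(t,x)\triangleq\xi(t,x+\gamma(t))$ is obtained by multiplying the $n$-th Fourier mode of $\xi$ by the adapted phase $e^{in\cdot\gamma(t)}$. By L\'evy's characterization it is a STWN. The change of coordinates turns $\cL_{V}$ into $\cL$ and $\xi$ into $\xi^{V}$, so we take $\eta_{k}^{V}\triangleq\eta_{k}(\xi^{V})$. Integration by parts in time shows that $\xi^{V}$ is a jointly measurable function of $(\gamma,\xi)$. Hence Fubini's theorem applies to measurable families of paths.
\end{proof}

\section{Proof of Theorem \ref{Theorem 1}}\label{Section 4}

\subsection{Lagrangian decomposition}
\hfill\\ In this subsection and the next, $u$ solves \eqref{NS} with $q\in\cQ$ and smooth deterministic initial data. We fix $t_{*}\in(0,1]$ and define
\[
\omega(t)\triangleq\min\{t/t_{*},1\}^{2},\qquad\cN(a)\triangleq1+\|\omega a\|_{L^{2}H^{m/2}}+\|a\|_{L^{\infty}H^{-2}}.
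\]
Constants may depend on $T$ and $t_{*}$, but not on the initial data.

\begin{proposition}\label{Proposition decomposition}
For every sufficiently large $K$ there is an event $\Omega_{K}$, with $\mathbb P(\Omega_{K}^{c})\lesssim_{M}\lambda_{K}^{-M}$ for all $M$, on which the following holds. There is a mean-zero, divergence-free field $a\in L^{\infty}H^{m/2+2\delta}$ such that, with $f\triangleq\cL a+B(a,a)$,
\begin{equation}\label{decomposition}
\|u-a\|_{L^{\infty}\cC^{-\beta}}\lesssim1,\qquad\|\omega f\|_{L^{2}H^{2\delta-m/2}}\lesssim\lambda_{K}^{-\delta}\cN(a)+\lambda_{K}^{4/\delta}.
\end{equation}
\end{proposition}

We first construct $a$. Fix a Schwartz function $\chi\geq0$ with integral one and Fourier support in $\{|n|\leq\frac18\}$, and let $\chi_{k}$ be the periodization of $\lambda_{k}^{d}\chi(\lambda_{k}\cdot)$. Put $b_{k}\triangleq0$ for $k\leq K$. For $k>K$, suppose that $b_{<k}\triangleq\sum_{j<k}b_{j}$ is known. Define
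\[
\bar v_{k}\triangleq S_{k-4}(u-b_{<k}),\qquad\dot\gamma^{k}_{y}(t)=V^{k}_{y}(t)\triangleq\bar v_{k}(t,\gamma_{y}^{k}(t)),\qquad\gamma_{y}^{k}(0)=y\in\T^{d}.
\]
For a family of fields $Y=(Y^{V})_{V}$, set
\[
\cI_{k}Y(t,x)\triangleq\int_{\T^{d}}\chi_{k}(x-\gamma_{y}^{k}(t))\,Y^{V_{y}^{k}}(t,x)\,dy .
\]
The flow preserves Lebesgue measure, so $\cI_{k}Y=Y$ whenever $Y$ does not depend on $V$. We define
\begin{equation}\label{Define b}
b_{k}\triangleq\PL\cI_{k}\psi_{k}(b_{<k}),\qquad\Sigma_{k}\triangleq\cI_{k}F_{k-1}(b_{<k}).
\end{equation}
This recursion defines continuous adapted processes on the whole probability space. The frequencies of $b_{k}$ lie in $\{\frac38\lambda_{k}\leq|n|\leq\frac{17}8\lambda_{k}\}$.

Let $\Omega_{K}$ be the event that
\begin{equation}\label{good event}
\int\|\eta_{l}^{V_{y}}\|_{L^{2}}^{2}\,dy+\iint\!\!\int_{0}^{1}\|\eta_{l}^{\vartheta V_{y}+(1-\vartheta)V'_{y'}}\|_{L^{2}}^{2}\,d\vartheta\,dy\,dy'\leq\lambda_{l}^{-40}
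\end{equation}
for all $l\geq K$ and all $V,V'$ among the zero family and the families $V^{k}$, $K<k\leq l+2$. All paths in \eqref{good event} are adapted. Hence Lemma \ref{Lemma frames}, Fubini's theorem, and Markov's inequality give $\mathbb P(\Omega_{K}^{c})\lesssim_{M}\lambda_{K}^{-M}$. We work on $\Omega_{K}$ from now on.

If $\|b_{j}\|_{\infty}\leq\lambda_{j}^{\beta}$ for $j<k$, then \eqref{psi bound} and \eqref{good event} give
\[
\|b_{k}\|_{\infty}\lesssim\|\cI_{k}\psi_{k}(b_{<k})\|_{\infty}\lesssim\lambda_{k}^{\beta-\delta}+\lambda_{k}^{2\beta-\sigma}+\lambda_{k}^{d-20}\lesssim\lambda_{k}^{\beta-\delta}.
\]
For large $K$ we conclude by induction that
\begin{equation}\label{b bound}
\|b_{k}\|_{\infty}\leq\lambda_{k}^{\beta}\qquad\forall\,k .
\end{equation}
We also need some qualitative regularity, for which constants may depend on $q$. For large $k$, \eqref{large k} and \eqref{b bound} give $\|b_{k}\|_{\infty}\lesssim\lambda_{k}^{\beta-\sigma}\|b_{<k}\|_{\infty}$, so $\sup_{k}\|b_{<k}\|_{\infty}<\infty$. It follows that $\|b_{k}\|_{\infty}\lesssim\lambda_{k}^{-\sigma}$. Since $\cC^{\sigma}$ is an algebra, \eqref{large k} then gives $\|b_{k}\|_{\infty}\lesssim\lambda_{k}^{-d}$. Thus
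\[
b\triangleq\sum_{k}b_{k}\quad\text{and}\quad v\triangleq u-b\quad\text{belong to }L^{\infty}H^{m/2+2\delta},
\]
and $\Sigma_{k}\to b\otimes b$ uniformly. By the frequency supports, $\bar v_{k}=S_{k-4}v$.

For the low frequencies, let $\Gamma\triangleq\lambda_{K}^{15}$ and $\mathsf c\triangleq(\cL+\Gamma)^{-1}\partial_{t}Z_{K}$, where $Z_{K}$ is taken at $V=0$. Integration by parts gives
\begin{equation}\label{by parts}
\mathsf c(t)=e^{-\Gamma t}P_{t}Z_{K}(t)+\int_{0}^{t}(\Gamma+\nu\Lambda^{m})e^{-\Gamma(t-t')}P_{t-t'}\big(Z_{K}(t)-Z_{K}(t')\big)dt'.
\end{equation}
So \eqref{psi bound} yields $\|\mathsf c\|_{L^{\infty}C^{1}}\lesssim\Gamma^{-1/3}\lambda_{K}^{4}=\lambda_{K}^{-1}$. We set
\[
a\triangleq v-\mathsf c .
\]
The first bound in \eqref{decomposition} follows from \eqref{b bound}. Moreover, $\cN\triangleq\cN(v)\approx\cN(a)$.

To compare different frames, let $\omega_{k}(t)\triangleq\omega(t+\tau_{k})$, $\mathsf w_{k}(x)\triangleq\lambda_{k}^{d}\langle\lambda_{k}x\rangle^{-10}$, and
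\[
[Y]_{k}^{2}\triangleq\int_{0}^{T}\omega_{k}(t)^{2}\int_{\T^{d}}\int_{\R^{d}}\mathsf w_{k}(x)\,\big|Y^{V_{y}^{k}}(t,\gamma_{y}^{k}(t)+x)\big|^{2}dx\,dy\,dt .
\]
By Jensen's inequality,
\begin{equation}\label{Jensen}
\|\omega\,\cI_{k}Y\|_{L^{2}L^{2}}\lesssim[Y]_{k}.
\end{equation}
We have $\omega_{k}(t)\lesssim\omega_{k}(t')$ for $t'\geq0$ with $0\leq t-t'\leq8\tau_{k}$, and $\mathsf w_{k}(x+x')\lesssim\mathsf w_{k}(x)\langle\lambda_{k}x'\rangle^{10}$. Hence convolution with $\mu_{k}$ in the moving coordinates is bounded for $[\cdot]_{k}$. So is convolution with $\lambda_{k}^{d}\varphi(\lambda_{k}\cdot)$ for a Schwartz function $\varphi$. Finally, $\omega_{k}\leq4\omega$ for $t\geq\tau_{k}$ and $\omega_{k}\lesssim\tau_{k}^{2}$ for $t\leq\tau_{k}$. As $\tau_{k}^{5/2}\lambda_{k}^{3}\leq1$, Bernstein's inequalities give
\begin{equation}\label{v bounds}
\|\omega_{k}\nabla S_{k}v\|_{L^{2}L^{2}}\lesssim\cN,\qquad\|\bar v_{k}\|_{\infty}\lesssim\lambda_{k}^{4}\cN .
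\end{equation}

\begin{lemma}\label{Lemma comparison}
For all $k>K$,
\begin{gather}
[\psi_{k}(b_{<k})-\cI_{k}\psi_{k}(b_{<k})]_{k}\lesssim\lambda_{k}^{\beta-m+\delta}\cN,\label{compare psi}\\
[F_{k-1}(b_{<k})-\Sigma_{k}]_{k}+[F_{k}(b_{<k+1})-\Sigma_{k+1}]_{k}\lesssim\lambda_{k}^{2\beta-m+\delta}\cN .\label{compare F}
\end{gather}
\end{lemma}

\begin{proof}
Let $j\in\{k-1,k\}$ and $k'\in\{k,k+1\}$. Let $Y$ be one of
\[
\psi_{k}(b_{<k}),\qquad F_{j}(b_{<j+1})-A_{j},\qquad A_{j,l}\quad(l>j),
\]
and let $(\mathsf s,l)$ be respectively $(\lambda_{k}^{\beta},k)$, $(\lambda_{k}^{2\beta},j)$, $(\lambda_{l}^{2\beta},l)$. By \eqref{b bound}, Proposition \ref{Proposition stress}, and Lemma \ref{Lemma frames},
\begin{equation}\label{two bounds}
|Y^{V}|\lesssim\mathsf s+\eta_{l}^{V},\qquad|\partial_{V}Y^{V}[h]|\lesssim\mathsf s\lambda_{k}\lambda_{l}^{-m}\,\bar\mu_{l}*|h|+\eta_{l}^{V}\|h\|_{\infty}.
\end{equation}
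We claim that
\begin{equation}\label{claim}
[Y-\cI_{k'}Y]_{k}\lesssim(\mathsf s\tau_{l}+\lambda_{l}^{-10})\cN .
\end{equation}
Since $2\beta-m+\delta<0$, summing \eqref{claim} over $l$ proves the lemma.

Write $\gamma=\gamma_{y}^{k}$, $\gamma'=\gamma_{y'}^{k'}$, and let $V,V'$ be their velocities. With $\mathcal M$ the spatial maximal function, put
\[
\mathsf g\triangleq\mathcal M(\nabla\bar v_{k})+\lambda_{k}|\bar v_{k+1}-\bar v_{k}|,\qquad J(t)\triangleq\mathsf g(t,\gamma(t))+\mathsf g(t,\gamma'(t)),
\]
and $D(t)\triangleq\lambda_{k}^{-1}+\dist(\gamma(t),\gamma'(t))$. The standard inequality
\[
|\varphi(x)-\varphi(x')|\lesssim\dist(x,x')\big(\mathcal M(\nabla\varphi)(x)+\mathcal M(\nabla\varphi)(x')\big)
\]
gives $|\dot D|\leq|V-V'|\lesssim DJ$. Fix $t$ and distinguish two cases.

If $\int_{t-\tau_{l}}^{t}J\leq1$, then Gronwall's inequality gives $|V-V'|(t')\lesssim D(t)J(t')$ for $t'\in[t-\tau_{l},t]$. In this case we integrate the second bound of \eqref{two bounds} along the segment from $V$ to $V'$. If $\int_{t-\tau_{l}}^{t}J>1$, we use the first bound together with $\mathsf s\leq\mathsf s\int_{t-\tau_{l}}^{t}J$. Let $\mu'$ be the sum of $\bar\mu_{l}$ and the uniform probability measure on $[0,\tau_{l}]$. Since $\lambda_{k}D\geq1$, in both cases
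\begin{equation}\label{pointwise}
|Y^{V}-Y^{V'}|(t,x)\lesssim\mathsf s\tau_{l}\,\lambda_{k}D(t)\,(\mu'*J)(t)+\lambda_{k}^{4}\cN\,\tilde\eta_{l}(t).
\end{equation}
Here $\tilde\eta_{l}\triangleq\eta_{l}^{V}+\eta_{l}^{V'}+\int_{0}^{1}\eta_{l}^{\vartheta V+(1-\vartheta)V'}d\vartheta$, and we used \eqref{v bounds}.

By Jensen's inequality, $[Y-\cI_{k'}Y]_{k}^{2}$ is at most the integral of the square of the right side of \eqref{pointwise} against $\omega_{k}^{2}\Theta\,dy\,dy'dt$, where
\[
\Theta\triangleq\int_{\R^{d}}\mathsf w_{k}(x)\chi_{k'}(\gamma(t)+x-\gamma'(t))\,dx\lesssim\lambda_{k}^{d}.
\]
Both flows preserve measure, and $\mathsf w_{k}$ and $\chi$ have finite second moments. Therefore the integrals of $\Theta(\lambda_{k}D(t))^{2}$ in $y$ alone and in $y'$ alone are bounded. Using measure preservation again, for every $t'$,
\[
\iint\Theta\,(\lambda_{k}D(t))^{2}J(t')^{2}\,dy\,dy'\lesssim\|\mathsf g(t')\|_{L^{2}}^{2}\lesssim\|\nabla S_{k}v(t')\|_{L^{2}}^{2}.
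\]
By Minkowski's inequality and \eqref{v bounds}, the first term of \eqref{pointwise} contributes $\lesssim\mathsf s\tau_{l}\cN$. By \eqref{good event}, the second contributes $\lesssim\lambda_{l}^{-10}\cN$. This proves \eqref{claim}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Proposition decomposition}]
It remains to estimate $f$.

\emph{Step 1: the equation of $b_{k}$.} Abbreviate $\psi=\psi_{k}(b_{<k})$, $F=F_{k-1}(b_{<k})$, $\tilde b_{k}=\cI_{k}\psi$, $V_{y}=V_{y}^{k}$, and $\chi^{y}=\chi_{k}(x-\gamma_{y}^{k}(t))$. We have $\cL_{V}\psi^{V}=\Delta_{k}\xi_{q}-\mathsf D_{k}F^{V}$ and $(\partial_{t}+V_{y}\cdot\nabla)\chi^{y}=0$. Consequently,
\begin{align*}
\cL\tilde b_{k}+\bar v_{k}\cdot\nabla\tilde b_{k}={}&\Delta_{k}\xi_{q}-\mathsf D_{k}\Sigma_{k}+\divergence\int(\bar v_{k}-V_{y})\otimes\chi^{y}\psi^{V_{y}}dy\\
&+\nu\,\cI_{k}\Lambda^{m}(\cI_{k}\psi-\psi)+\cI_{k}\mathsf D_{k}(\Sigma_{k}-F).
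\end{align*}
The last three terms have frequencies $\approx\lambda_{k}$. We estimate them, multiplied by $\omega$, in $L^{2}L^{2}$. For the first we use $|\psi^{V}|\lesssim\lambda_{k}^{\beta}+\eta_{k}^{V}$ and
\[
\Big\|\int|\bar v_{k}-V_{y}|\chi^{y}dy\Big\|_{L^{2}}\leq\int\chi_{k}(x')\|\bar v_{k}-\bar v_{k}(\cdot-x')\|_{L^{2}}dx'\lesssim\lambda_{k}^{-1}\|\nabla\bar v_{k}\|_{L^{2}}.
\]
Together with \eqref{good event} and \eqref{v bounds}, this gives the bound $\lambda_{k}^{\beta}\cN$. By \eqref{Jensen} and Lemma \ref{Lemma comparison}, the other two are bounded by $\lambda_{k}^{\beta+\delta}\cN$ and $\lambda_{k}^{2\beta-\sigma+\delta}\cN\leq\lambda_{k}^{\beta+\delta}\cN$.

Next, write $\tilde b_{k}=b_{k}+\nabla\pi_{k}$, so that $\|\nabla\pi_{k}\|_{\infty}\lesssim\lambda_{k}^{\beta}$. We have
\[
\PL(\bar v_{k}\cdot\nabla\nabla\pi_{k})=-\PL\sum_{i}\partial_{i}\pi_{k}\nabla(\bar v_{k})_{i},
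\]
which obeys the bound $\lambda_{k}^{\beta}\cN$ as well. Applying $\PL$, we arrive at
\begin{equation}\label{equation of b}
\cL b_{k}+B(\bar v_{k},b_{k})=\Delta_{k}\xi_{q}-\mathsf D_{k}\Sigma_{k}+f_{k},
\end{equation}
with $\|\omega f_{k}\|_{L^{2}H^{2\delta-m/2}}\lesssim\lambda_{k}^{\beta+3\delta-m/2}\cN\leq\lambda_{k}^{-7\delta}\cN$.

\emph{Step 2: the equation of $a$.} Subtract the equation of $\mathsf c$ and the sum of \eqref{equation of b} from \eqref{NS}. The noise cancels, and
\[
f=\Gamma\mathsf c+\big(B(a,a)-B(v,v)\big)-\sum_{k>K}f_{k}-\mathrm I-\mathrm{II},
\]
where
\begin{align*}
\mathrm I&\triangleq\sum_{k>K}\Big(B(b_{k},\bar v_{k})+\sum_{j\geq k-3}\big(B(\Delta_{j}v,b_{k})+B(b_{k},\Delta_{j}v)\big)\Big),\\
\mathrm{II}&\triangleq B(b,b)-\sum_{k>K}\mathsf D_{k}\Sigma_{k}-S_{K}\PL\divergence A_{K}^{0}.
\end{align*}
The first three terms of $f$ satisfy \eqref{decomposition}, because $\|\mathsf c\|_{L^{\infty}C^{1}}\lesssim\lambda_{K}^{-1}$. For the others, note that $m\geq2$ implies
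\begin{equation}\label{div bound}
\|\PL\divergence E\|_{H^{2\delta-m/2}}\lesssim\lambda_{j}^{2\delta}\|E\|_{L^{2}}\quad\text{if $E$ has frequencies }\lesssim\lambda_{j}.
\end{equation}
The term $B(b_{k},\bar v_{k})$ has frequencies $\approx\lambda_{k}$ and $L^{2}$-norm $\lesssim\lambda_{k}^{\beta}\|\nabla v\|_{L^{2}}$. Also, $\|\Delta_{j}v\otimes b_{k}\|_{L^{2}}\lesssim\lambda_{j}^{-m/2}\lambda_{k}^{\beta}\|v\|_{H^{m/2}}$. Hence $\|\omega\,\mathrm I\|_{L^{2}H^{2\delta-m/2}}\lesssim\lambda_{K}^{-8\delta}\cN$.

\emph{Step 3: the Reynolds stress.} Let $E_{l}\triangleq\Pi_{l-1}\Sigma_{l+1}-\Sigma_{l}$. Since $\Sigma_{l}\to b\otimes b$, and $\mathsf D_{k}\Pi_{l-1}=\mathsf D_{k}$ for $l\geq k$, telescoping gives
\[
\mathrm{II}=\sum_{l>K}S_{l}\PL\divergence E_{l}+S_{K}\PL\divergence(\Sigma_{K+1}-A_{K}^{0}).
\]
We split
\[
E_{l}=\cI_{l}\Pi_{l-1}\big(\Sigma_{l+1}-F_{l}(b_{<l+1})\big)+\cI_{l}\big(\Pi_{l-1}F_{l}(b_{<l+1})-F_{l-1}(b_{<l})\big).
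\]
The first part is controlled by \eqref{Jensen} and \eqref{compare F}. For the second we use \eqref{consistency} with $U\approx\lambda_{l}^{\beta}$. The function under the convolution is
\[
b_{l}-\psi_{l}(b_{<l})=\PL\big(\cI_{l}\psi_{l}(b_{<l})-\psi_{l}(b_{<l})\big),
\]
which is controlled by \eqref{compare psi}. Thus $\|\omega E_{l}\|_{L^{2}L^{2}}\lesssim\lambda_{l}^{2\beta-m+\delta}\cN\leq\lambda_{l}^{-19\delta}\cN$, and \eqref{div bound} allows us to sum over $l$.

Finally, $\Sigma_{K+1}-A_{K}^{0}=\sum_{l>K}\cI_{K+1}(A_{K,l}-A_{K,l}^{0})$. For $l\leq K/\delta$ we use \eqref{F bound}. For $l>K/\delta$ we integrate \eqref{V derivative} along the segment from $0$ to $V_{y}^{K+1}$. By \eqref{good event} and \eqref{v bounds},
\[
\|\Sigma_{K+1}-A_{K}^{0}\|_{L^{2}L^{2}}\lesssim\lambda_{K}^{3/\delta}+\sum_{l>K/\delta}\big(\lambda_{K}^{5}\lambda_{l}^{-20\delta}+\lambda_{l}^{-10}\big)\cN\lesssim\lambda_{K}^{3/\delta}+\lambda_{K}^{-10}\cN .
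\]
One more use of \eqref{div bound} completes the proof of Proposition \ref{Proposition decomposition}.
\end{proof}

\subsection{$L^{2}$- and higher-order estimates}

\begin{proposition}\label{Proposition energy}
Let $M_{0}\triangleq\|u\|_{L^{\infty}(0,t_{*};H^{-2})}$ and let $K$ be sufficiently large. On $\Omega_{K}$,
\begin{gather}
\|u\|_{L^{\infty}(t_{*},T;H^{-2})}+\|u\|_{L^{2}(t_{*},T;\cC^{-\beta})}\leq C_{T}(M_{0}+\lambda_{K}^{4/\delta}),\label{energy 1}\\
\|u(t)\|_{H^{-2}}\leq(Ce^{-ct}+C_{T}\lambda_{K}^{-\delta})M_{0}+C_{T}\lambda_{K}^{4/\delta}\qquad\forall\,t\in[t_{*},T],\label{energy 2}\\
\|u\|_{L^{\infty}(t_{*},T;\cC^{2\delta-\sigma})}\leq\exp\big(C_{T}(M_{0}+\lambda_{K}^{4/\delta})^{2}\big),\label{energy 3}
\end{gather}
where $c,C>0$ do not depend on $T$.
\end{proposition}

\begin{proof}
We have $\omega\omega'\lesssim\omega^{4/3}1_{\{t<t_{*}\}}$ and $\|a\|_{L^{2}}^{2}\lesssim\|a\|_{H^{1}}^{4/3}\|a\|_{H^{-2}}^{2/3}$. Since $\langle B(a,a),a\rangle=0$, Young's inequality gives
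\begin{equation}\label{L2 estimate}
\frac d{dt}\|\omega a\|_{L^{2}}^{2}+\nu\|\omega a\|_{\dot H^{m/2}}^{2}\leq C\|\omega f\|_{H^{-m/2}}^{2}+C1_{\{t<t_{*}\}}\|a\|_{H^{-2}}^{2}.
\end{equation}
On $[0,t_{*}]$ we have $\|a\|_{H^{-2}}\leq M_{0}+C_{T}$. Integrating \eqref{L2 estimate} and using \eqref{decomposition}, we find
\[
\cN(a)\lesssim M_{0}+\lambda_{K}^{-\delta}\cN(a)+\lambda_{K}^{4/\delta}.
\]
As $\cN(a)<\infty$, for large $K$ this yields $\cN(a)\lesssim M_{0}+\lambda_{K}^{4/\delta}$. Now \eqref{energy 1} follows from $H^{m/2}\subset\cC^{1-m/2}\subset\cC^{-\beta}$. We obtain \eqref{energy 2} from \eqref{L2 estimate}, Poincar\'e's inequality, and \eqref{decomposition}.

The product estimate and interpolation give
\[
\|a\otimes a\|_{H^{2\delta+1-m/2}}\lesssim\|a\|_{H^{\delta+m/4}}^{2}\lesssim\|a\|_{H^{m/2}}\|a\|_{H^{2\delta}}.
\]
Therefore
\[
\frac d{dt}\|a\|_{H^{2\delta}}^{2}\lesssim\|a\|_{H^{m/2}}^{2}\|a\|_{H^{2\delta}}^{2}+\|f\|_{H^{2\delta-m/2}}^{2}.
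\]
At some time in $[t_{*}/2,t_{*}]$ we have $\|a\|_{H^{2\delta}}\lesssim\cN(a)$. Gronwall's inequality from that time on and $H^{2\delta}\subset\cC^{2\delta-\sigma}$ prove \eqref{energy 3}.
\end{proof}

\subsection{Local theory}
\hfill\\ In this subsection $V=0$. Let $q,q'\in\cQ$ and $|\zeta|\leq1$. We consider complex-valued solutions, smooth in space, of
\begin{equation}\label{complex equation}
\cL u+B(u,u)=\xi_{q+\zeta q'}+\cL g,\qquad u(0)=g(0).
\end{equation}
Here $g$ is smooth, mean-zero, divergence-free, and satisfies
\begin{equation}\label{g bound}
\|\Delta_{k}g(t)\|_{L^{\infty}}\leq\mathsf H\lambda_{k}^{\beta}e^{-c_{0}\lambda_{k}^{m}t}\qquad\forall\,k,\ t .
\end{equation}
Such a solution can be continued as long as it stays bounded in $\cC^{-\beta}$. This follows from the usual contraction argument in the norm $\sup_{t}t^{\beta/m}\|\cdot\|_{L^{\infty}}$, which applies because $\beta<\frac m2\leq m-1$.

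Let $\Omega_{K}'$ be the event that $\|\eta_{k}\|_{L^{2}}\leq\lambda_{k}^{-20}$ for all $k\geq K$, so that $\mathbb P((\Omega_{K}')^{c})\lesssim\lambda_{K}^{-1}$. Below, $K$ is large depending on $\mathsf H$, and constants may depend on $\mathsf H$.

\begin{lemma}\label{Lemma regularity}
Let $\lambda_{K}^{\beta}\leq R\leq\lambda_{K}^{\sigma-\delta}$ and $U_{k}\triangleq2R+C_{0}\lambda_{k}^{\beta}$, with a suitable $C_{0}=C_{0}(\mathsf H)\geq1$. On $\Omega_{K}'$, suppose that $|S_{K}u|\leq R$ on $[0,T']\subset[0,T]$. Then, on $[0,T']$,
\begin{equation}\label{high modes}
|S_{k}u|\leq U_{k},\qquad|\Delta_{k}(u-g)|\lesssim\lambda_{k}^{\beta-\delta}+\lambda_{k}^{-\sigma}U_{k}^{2}\qquad\forall\,k>K .
\end{equation}
Moreover,
\begin{equation}\label{low modes}
\cL S_{K}(u-g)=\partial_{t}Z_{K}-S_{K}\PL\divergence\mathsf E,\qquad\|\mathsf E\|_{L^{1}(I;L^{\infty})}\lesssim R\lambda_{K}^{\beta-m}
\end{equation}
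for every interval $I\subset[0,T']$ of length at most $t_{K}$.
\end{lemma}

\begin{proof}
Choose $C_{0}$ so that $|S_{k}g|+|(S_{k}-S_{K})g|\leq\frac12C_{0}\lambda_{k}^{\beta}$ for $k>K$. The function $\sup_{k>K}\|S_{k}u(t)\|_{L^{\infty}}/U_{k}$ is continuous in $t$ and is at most $\frac12$ at $t=0$. So we may assume that it is at most $1$ on $[0,T']$, provided that we improve this bound to $\frac34$. All norms below are taken over $[0,T']$. Define
\[
E_{l}\triangleq\Pi_{l-1}F_{l}(S_{l}u)-F_{l-1}(S_{l-1}u),\qquad e_{k}\triangleq\sum_{l\geq k}\|E_{l}\|_{L^{1}L^{\infty}}.
\]
By \eqref{large k} and the smoothness of $u$, we have $e_{k}<\infty$ and $F_{l}(S_{l}u)\to u\otimes u$. Hence, for $k>K$,
\begin{equation}\label{defect}
\Delta_{k}u-\psi_{k}(S_{k-1}u)=\Delta_{k}g+\sum_{l\geq k}G_{k}E_{l}.
\end{equation}
The $L^{1}L^{\infty}$-norm of the right side is $\lesssim\lambda_{k}^{\beta-m}+\lambda_{k}^{-\sigma}e_{k}$. Now \eqref{consistency} gives
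\[
e_{k}\lesssim\sum_{l\geq k}\big(U_{l}\lambda_{l}^{\beta-m}+U_{l}\lambda_{l}^{-\sigma}e_{l}+\lambda_{l}^{-3}\big)\lesssim U_{k}\lambda_{k}^{\beta-m}+\lambda_{k}^{-\delta}e_{k}.
\]
Thus $e_{k}\lesssim U_{k}\lambda_{k}^{\beta-m}$, and $\lambda_{k}e_{k}\lesssim\lambda_{k}^{-\sigma}U_{k}^{2}$. The second bound in \eqref{high modes} follows from \eqref{defect} and \eqref{psi bound}. Summing it over the scales between $K$ and $k$, we obtain
\[
|S_{k}u|\leq R+\tfrac12C_{0}\lambda_{k}^{\beta}+C\lambda_{K}^{-\delta}U_{k}\leq\tfrac34U_{k}.
\]
Finally, \eqref{low modes} holds with $\mathsf E\triangleq F_{K}(S_{K}u)-A_{K}+\sum_{l>K}E_{l}$, by \eqref{F bound} and the bound on $e_{K+1}$.
\end{proof}

\begin{corollary}\label{Corollary local}
On $\Omega_{K}'$ the following hold.
\begin{enumerate}[label=(\alph*)]
\item The solution of \eqref{complex equation} exists on $[0,t_{K}]$, and $\|u-g\|_{\cC^{-\beta}}\lesssim\lambda_{K}^{-\delta}$ there.
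\item Let $g(t)=P_{t}g(0)$ and $R=\lambda_{K}^{\sigma-\delta}$. Suppose that $|S_{K}u|\leq R$ on $[0,T']$ and $|S_{K}u(T')|\leq R/2$. Then $u$ exists up to time $\min\{T'+t_{K},T\}$, and satisfies $|S_{K}u|\leq R$ and $\|u\|_{\cC^{-\beta}}\lesssim R$ up to that time.
\end{enumerate}
\end{corollary}

\begin{proof}
As long as $|S_{K}u|\leq R$, \eqref{high modes} gives $\|u\|_{\cC^{-\beta}}\lesssim R$, so the solution can be continued. Apply Duhamel's formula to \eqref{low modes} on an interval of length at most $t_{K}$. Integrating by parts as in \eqref{by parts}, we see that $Z_{K}$ contributes $O(t_{K}^{1/3}\lambda_{K}^{4})=O(\lambda_{K}^{-1})$. The term $\mathsf E$ contributes $O(\lambda_{k}R\lambda_{K}^{\beta-m})$ at frequency $\lambda_{k}\lesssim\lambda_{K}$.

In case (b), $S_{K}u$ therefore changes by at most $C(t_{K}\lambda_{K}^{m}R+\lambda_{K}^{-1}+R\lambda_{K}^{\beta-\sigma})\leq R/4$, so the bound persists. In case (a), take $R=C_{0}\lambda_{K}^{\beta}$. Then $|S_{K}g|\leq R/2$ and $|S_{K}(u-g)|\leq R/4$, so the bound persists again. Moreover,
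\[
\|S_{K}(u-g)\|_{\cC^{-\beta}}\lesssim\lambda_{K}^{-1}+\max\{1,\lambda_{K}^{1-\beta}\}\lambda_{K}^{2\beta-m}\lesssim\lambda_{K}^{-\delta}.
\]
By \eqref{high modes}, $(1-S_{K})(u-g)$ obeys the same bound.
\end{proof}

\subsection{Convergence}

\begin{proposition}\label{Proposition stability}
For all $\mathsf H,T\geq1$ and $\varsigma>0$ there are $e_{0},C>0$ with the following property. Let $q,q'\in\cQ$, and let $u_{0},u_{0}'\in\cX_{\beta}$ be smooth with norms at most $\mathsf H$. Let $u^{(e)}$ solve \eqref{NS} with symbol $q+eq'$ and initial data $u_{0}+eu_{0}'$. Then, for $0\leq e\leq e_{0}$,
\[
\mathbb P\big(\|u^{(e)}-u^{(0)}\|_{L^{\infty}\cC^{-\beta}}\leq Ce\big)\geq1-\varsigma .
\]
\end{proposition}

\begin{proof}
Corollary \ref{Corollary local}(a) bounds $u^{(0)}$ in $\cC^{-\beta}$ on a deterministic interval $[0,t_{*}]$, with probability at least $1-\varsigma/3$. We then apply \eqref{energy 3} with this $t_{*}$. It gives a constant $C'=C'(\mathsf H,T,\varsigma)$ such that $\|u^{(0)}\|_{L^{\infty}\cC^{2\delta-\sigma}}\leq C'$ with probability at least $1-2\varsigma/3$.

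Let $R=\lambda_{K}^{\sigma-\delta}$. Choose $K$ so large that the last bound implies $|S_{K}u^{(0)}|\leq R/4$ on $[0,T]$, that $|S_{K}(u_{0}+\zeta u_{0}')|\leq R$ for $|\zeta|\leq1$, and that $\mathbb P(\Omega_{K}')\geq1-\varsigma/3$. We work on the intersection of these events. Let $u^{(\zeta)}$ solve \eqref{complex equation} with $g=P_{t}(u_{0}+\zeta u_{0}')$. It is holomorphic in $\zeta$ wherever it exists, since it is obtained by iterating analytic contractions.

We claim that, for $|\zeta|<8^{-i}$, the solution $u^{(\zeta)}$ exists up to $T_{i}\triangleq\min\{it_{K},T\}$ and satisfies $|S_{K}u^{(\zeta)}|\leq R$. This is true for $i=0$. If it is true for $i$, the Schwarz lemma gives
\[
|S_{K}(u^{(\zeta)}-u^{(0)})(T_{i})|\leq2R\,8^{i}|\zeta|\leq R/4\qquad\text{for }|\zeta|<8^{-i-1}.
\]
Corollary \ref{Corollary local}(b) then proves the claim for $i+1$. For $i=\lceil T/t_{K}\rceil$, we conclude that $\|u^{(\zeta)}\|_{L^{\infty}\cC^{-\beta}}\lesssim R$ on the disc $|\zeta|<8^{-i}$. A last application of the Schwarz lemma completes the proof.
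\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem 1}]
Let $q$ have order $\theta$, and let $\rho,\rho'$ be two mollifiers. For $\varepsilon'\leq\varepsilon\leq1$, both
\[
q\rho(\varepsilon\,\cdot)\qquad\text{and}\qquad\varepsilon^{\theta-\bar\theta}q\,\big(\rho'(\varepsilon'\cdot)-\rho(\varepsilon\,\cdot)\big)
\]
belong to $\cQ$. Also, $\rho(\varepsilon D)\uin\to\uin$ in $\cX_{\beta}$. Apply Proposition \ref{Proposition stability}, with $e$ the larger of $\varepsilon^{\bar\theta-\theta}$ and the distance between the two initial data. It shows that $u^{\varepsilon}$ is Cauchy in probability in $C([0,T];\cX_{\beta})$ and that the limit does not depend on $\rho$. It also shows that the limit is the same for any smooth initial data converging to $\uin$, and that it is continuous in probability in $\uin$. In particular, the transition semigroups of $u^{\varepsilon}$ converge along convergent initial data on bounded continuous functions. So the Markov property passes to the limit, and $\mathcal P_{t}$ is Feller.
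\end{proof}

\section{Proof of Theorem \ref{Theorem 2}}\label{Section 5}

\subsection{Existence}
\hfill\\ We first consider $u=u^{\varepsilon}$, and write $\mathsf M(t)\triangleq\|u\|_{L^{\infty}(t,t+1;H^{-2})}$. Apply Proposition \ref{Proposition energy} with $t_{*}=1$ and $T=L+2$, where $L\geq1$ is such that $Ce^{-cL}\leq\frac14$ in \eqref{energy 2}. Choose $K_{1}$ large with $C_{T}\lambda_{K_{1}}^{-\delta}\leq\frac14$, and let $K\geq K_{1}$ be the least integer for which $\Omega_{K}$ occurs. Then $\lambda_{K}$ has all moments. We obtain
\[
\mathsf M(L)\leq\tfrac12\mathsf M(0)+\Xi_{0},\qquad\mathcal E(t)\leq C\,\mathsf M(0)+\Xi_{0}\quad(1\leq t\leq L+1),
\]
where the moments of $\Xi_{0}$ are bounded independently of $\varepsilon$ and of the initial data. By the Markov property, the same holds from each time $jL$ on, with a variable $\Xi_{j}$. Hence, for $jL+1\leq t\leq(j+1)L+1$,
\[
\mathcal E(t)\leq C2^{-j}\mathsf M(0)+C\sum_{i\leq j}2^{i-j}\Xi_{i}.
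\]
This proves \eqref{uniform} for $u^{\varepsilon}$. Theorem \ref{Theorem 1} and Fatou's lemma give part (1).

Apply part (1) with $\uin=0$ and some $\beta'<\beta$ that satisfies \eqref{range}. Bounded sets of $\cX_{\beta'}$ are relatively compact in $\cX_{\beta}$. Therefore the time averages of the laws of $u(t)$ are tight, and the Krylov-Bogoliubov argument gives an invariant measure. Under any invariant measure, the law of $\mathcal E(t)$ does not depend on $t$. Letting $t\to\infty$ in \eqref{uniform} shows that $\E[\mathcal E(1)^{M}]\leq C_{M}$, which proves part (2).

\subsection{Uniqueness}
\hfill\\ As in \cite{HM18}, we compensate a change of the initial data by a shift of the noise. Let $q$ be as in part (3), take $\rho=1$ near the origin, and write $\|\cdot\|$ for the norm of $\cX_{\beta}$. For $w\in\cX_{\beta}$ and $t\leq t_{K}$, define
\[
g_{w}(t)\triangleq P_{t}\Big(w-\frac t{t_{K}}S_{8K}w\Big).
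\]
This function satisfies \eqref{g bound} with $\mathsf H\lesssim\|w\|$. Since $\lambda_{8K}^{m}t_{K}\geq\lambda_{K}$, we have $\|g_{w}(t_{K})\|\lesssim\lambda_{K}^{-1}\|w\|$. By the lower bound on $q$,
\[
\cL g_{w}=q(D)h_{w},\qquad\|h_{w}\|_{L^{2}(0,t_{K};L^{2})}\lesssim\lambda_{K}^{C}\|w\|.
\]
The shift $h_{w}$ is deterministic and has finitely many modes, so the mollification does not affect it for small $\varepsilon$. By the Cameron-Martin theorem, the laws of $\xi$ and $\xi+h_{w}$ are equivalent, with total variation distance $\lesssim\lambda_{K}^{C}\|w\|$. In particular, Theorem \ref{Theorem 1} also holds for the noise $\xi+h_{w}$. We may therefore derive the estimates below for the approximations and pass to the limit.

First take $g=g_{w}$ with $w=\uin$ in Corollary \ref{Corollary local}(a). For large $K$, it shows that the solution driven by $\xi+h_{w}$ has norm $\lesssim\lambda_{K}^{-\delta}$ at time $t_{K}$ with positive probability, uniformly over bounded sets of $\uin$. By equivalence of the laws, the same event has positive probability for the noise $\xi$. Hence $0$ lies in the support of every invariant measure.

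Next, let $\|u_{1}\|\leq\mathsf H$, $w=u_{2}-u_{1}$, and $0<e=\|w\|\leq\frac12$. Let $u^{(\zeta)}$ solve \eqref{complex equation} with $q'=0$ and $g^{(\zeta)}=P_{t}u_{1}+\zeta e^{-1}g_{w}$, $|\zeta|<1$. On $\Omega_{K}'$, the function $u^{(\zeta)}-g^{(\zeta)}$ is holomorphic and bounded by $C\lambda_{K}^{-\delta}$. For large $K$ the Schwarz lemma gives
\[
\|u^{(e)}(t_{K})-u^{(0)}(t_{K})\|\leq C\lambda_{K}^{-\delta}e\leq\lambda_{K}^{-\delta/2}e .
\]
Here $u^{(e)}$ starts from $u_{2}$ and is driven by $\xi+h_{w}$. Thus $\mathcal P_{t_{K}}(u_{1},\cdot)$ and $\mathcal P_{t_{K}}(u_{2},\cdot)$ have a coupling under which the distance is at most $\lambda_{K}^{-\delta/2}e$, outside an event of probability $\lesssim_{\mathsf H}\lambda_{K}^{-1}+\lambda_{K}^{C}e$.

Choose such couplings measurably, for instance as optimal couplings, and apply them successively for $K=K_{1},K_{1}+1,\dots$. Let $u$ denote the solution from $u_{1}$. The distance tends to zero outside an event of probability at most
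\[
\mathbb P\Big(\sup_{t\leq1}\|u(t)\|>\mathsf H\Big)+C_{\mathsf H}\lambda_{K_{1}}^{-1}+C_{\mathsf H}\,e\sum_{K\geq K_{1}}\lambda_{K}^{C}\prod_{K_{1}\leq j<K}\lambda_{j}^{-\delta/2},
\]
and the series converges. By continuity of the paths, this quantity bounds the total variation distance between the two laws at time $\sum_{K\geq K_{1}}t_{K}\leq1$, and hence at time $1$. It can be made arbitrarily small by choosing first $\mathsf H$, then $K_{1}$, then $e$. So $\mathcal P_{1}$ is strong Feller.

Distinct ergodic invariant measures of a strong Feller semigroup have disjoint supports (see, e.g., \cite[Section 3]{HM06}). All the supports contain $0$, so the invariant measure is unique. This completes the proof of Theorem \ref{Theorem 2}. \qed

\section{Proof of Proposition \ref{Proposition stress}}\label{Section 6}

To treat $\partial_{V}$ at the same time as $\phi$, we put $V=h$ in the definitions of $\mathbf F_{k}$ and $\boldsymbol\psi_{k}$, and expand $\cL_{h}^{-1}=\sum_{j}(-\cL^{-1}h\cdot\nabla)^{j}\cL^{-1}$. We obtain formal series in $\xi$ and $\Phi=(\phi,h)$, which still satisfy \eqref{recursion}. Their terms linear in $h$ are the derivatives in $V$. Let $\mathbf F_{k}^{p,r}$ and $\boldsymbol\psi_{k}^{p,r}$ be the parts of degree $p$ in $\xi$ and $r$ in $\Phi$, regarded as symmetric $r$-linear operators. From now on $X_{k}$ and $G_{k}$ are taken at $V=0$. For $z=(t,x)$ let $|z|\triangleq|t|^{1/m}+|x|$. A \emph{cell of side} $\ell$ is the product of an interval of length $\ell^{m}$ and a cube of side $\ell$.

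\begin{define}
A random $r$-linear operator $\mathsf K$ (a random field if $r=0$) has \emph{size $\mathsf s$ at scale $k$} if for each $z$, almost surely, for all continuous inputs,
\begin{equation}\label{size}
\mathsf K(\Phi_{1},\dots,\Phi_{r})(z)=\mathsf s\int\kappa(z,w)\big(\Phi_{1}(z-w_{1}),\dots,\Phi_{r}(z-w_{r})\big)\,\mu(dw).
\end{equation}
Here $\mu$ is a deterministic measure on some parameter space. The shifts $w_{i}\in[0,\infty)\times\R^{d}$ and a radius $\varrho\geq1$ are measurable functions of $w$, and $\kappa$ is a jointly measurable random $r$-linear form. We require that:
\begin{enumerate}[label=(\roman*)]
\item $|w_{i}|\leq\varrho/\lambda_{k}$, and $\kappa(z,w)$ depends only on the noise within distance $\varrho/\lambda_{k}$ of $z$;
\item $\int\varrho^{M}d\mu\lesssim_{M}1$ and $\sup_{z,w}\E|\kappa(z,w)|^{M}\lesssim_{M}1$ for all $M$.
\end{enumerate}
\end{define}

Sizes multiply under composition: we take the product of the parameter spaces, add the radii, and use H\"older's inequality. If $\mathsf K_{l}$ has size $\mathsf s_{l}$ at scale $l\geq k$, with uniform constants, then $\sum_{l}\mathsf K_{l}$ has size $\sum_{l}\mathsf s_{l}$ at scale $k$. Neighboring scales are interchangeable.

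The kernel of $G_{k}$ is bounded by $C_{M}\lambda_{k}^{d+1}\langle\lambda_{k}|z|\rangle^{-M}$, so $G_{k}$ has size $\lambda_{k}^{-\sigma}$ at scale $k$. So does $(h,\phi)\mapsto\cL^{-1}(h\cdot\nabla\phi)$ on frequencies $\approx\lambda_{k}$, and $\Pi_{k}$ has size $1$. By \eqref{symbol}, $X_{k}$ is the integral of $\xi$ against a kernel bounded by $C_{M}\lambda_{k}^{d+\bar\theta}\langle\lambda_{k}|z|\rangle^{-M}$. Cutting this kernel into cells of side $\lambda_{k}^{-1}$ shows that $X_{k}$ has size $\lambda_{k}^{d+\bar\theta-(d+m)/2}=\lambda_{k}^{\sigma-s}$.

\begin{lemma}\label{Lemma averaging}
Let $\mathsf K$ have size $\mathsf s$ at scale $l\geq k$.
\begin{enumerate}[label=(\alph*)]
\item If $r=0$ and $\E\mathsf K$ does not depend on $x$, then $G_{k}\mathsf K$ has size $\mathsf s\lambda_{k}^{-\sigma}(\lambda_{k}/\lambda_{l})^{(d+m)/2}$ at scale $k$.
\item If $r=1$ and $\E\mathsf K\Phi=0$ for all deterministic $\Phi$ that do not depend on $x$, then $\Pi_{k}\mathsf K\Pi_{k}$ has size $\mathsf s\lambda_{k}/\lambda_{l}$ at scale $k$. Its time shifts are those of $\mathsf K$.
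\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kappa^{\circ}\triangleq\kappa-\E\kappa$ and $\ell\triangleq\varrho(w)/\lambda_{l}$. For deterministic $g$, the integrals of $g\kappa^{\circ}(\cdot,w)$ over the cells of side $\ell$ are centered. By (i) they fall into a bounded number of families of independent variables. The Marcinkiewicz-Zygmund and Cauchy-Schwarz inequalities give the first of the bounds
\begin{equation}\label{CLT}
\begin{aligned}
\Big\|\int g(z)\kappa^{\circ}(z,w)dz\Big\|_{L^{M}(\Omega)}&\lesssim_{M}\ell^{\frac{d+m}2}\|g\|_{L^{2}},\\
\Big\|\int g(x)\kappa^{\circ}(t,x,w)dx\Big\|_{L^{M}(\Omega)}&\lesssim_{M}\ell^{\frac d2}\|g\|_{L^{2}}.
\end{aligned}
\end{equation}
The second is proved in the same way with cubes at a fixed time.

(a) Since $G_{k}\E\mathsf K=0$, we may replace $\kappa$ by $\kappa^{\circ}$. Cut the kernel of $G_{k}$ into cells $I$ of side $\lambda_{k}^{-1}$. Its norm in $L^{2}(I)$ is $\lesssim_{M}\lambda_{k}^{-\sigma+(d+m)/2}\langle\lambda_{k}\dist(I,0)\rangle^{-M}$. Take $(w,I)$ as the new parameter and $\varrho+C\langle\lambda_{k}\dist(I,0)\rangle$ as the new radius. Then \eqref{CLT} gives the claim, the factor $\varrho^{(d+m)/2}$ being absorbed into the measure.

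(b) Let $\varphi$ be the kernel of $\Pi_{k}$ and write $w_{1}=(t',x_{1})$. By hypothesis, $\E\mathsf K$ annihilates the input $\Pi_{k}\Phi(\cdot,x)$ with $x$ frozen. Therefore
\[
(\E\mathsf K)\Pi_{k}\Phi(z)=\mathsf s\int\E\kappa(z,w)\int\big(\varphi(x'-x_{1})-\varphi(x')\big)\Phi(t-t',x-x')\,dx'\mu(dw).
\]
We have $\int|\varphi(x'-x_{1})-\varphi(x')|\langle\lambda_{k}x'\rangle^{M}dx'\lesssim\varrho^{M+1}\lambda_{k}/\lambda_{l}$, so this part has the claimed size.

In $\Pi_{k}(\mathsf K-\E\mathsf K)\Pi_{k}\Phi(z)$, the coefficient of $\Phi(t-t',x-x_{1}-x')$ is
\[
\mathsf s\int\varphi(x'')\varphi(x'-x'')\kappa^{\circ}(t,x-x'',w)\,dx''.
\]
Cut this integral into cubes $I$ of side $\lambda_{k}^{-1}$ and take $(w,x',I)$ as the new parameter. By \eqref{CLT}, each piece carries the weight $\ell^{d/2}\|\varphi\,\varphi(x'-\cdot)\|_{L^{2}(I)}$. These weights decay rapidly in $\lambda_{k}x'$ and $\lambda_{k}\dist(I,0)$. Their total mass in $(x',I)$ is $\lesssim(\varrho\lambda_{k}/\lambda_{l})^{d/2}$. Since $d\geq2$, the claim follows.
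\end{proof}

\begin{lemma}\label{Lemma sizes}
Let $\mathbf E_{k}^{p,r}\triangleq\mathbf F_{k-1}^{p,r}-\Pi_{k-1}\mathbf F_{k}^{p,r}(\Pi_{k-1}\,\cdot)$. At scale $k$, the operator $\boldsymbol\psi_{k}^{p,r}$ has size $\lambda_{k}^{(1-r)\sigma-ps}$, and $\mathbf E_{k}^{p,r}$ has size $\lambda_{k}^{(2-r)\sigma-ps}$. If $r\geq1$, then $\mathbf F_{k}^{p,r}$ has size $\lambda_{k}^{(2-r)\sigma-ps}$ as well.
\end{lemma}

\begin{proof}
We use induction on $(p+r,p)$ in lexicographic order. For $p+r\leq1$ the only non-zero term is $\boldsymbol\psi_{k}^{1,0}=X_{k}$. Let $p+r\geq2$.

By \eqref{recursion}, $\mathbf E_{k}^{p,r}$ is a finite sum of terms $\Pi_{k-1}\mathbf F_{k}^{p',r'}(\dots)$. Each argument is $\Pi_{k-1}\Phi$ or some $\boldsymbol\psi_{k}^{p_{i},r_{i}}$, and at least one argument is of the second kind. In particular $r'\geq1$. Since $p'+r'\geq2$, we have $p_{i}+r_{i}<p+r$. Also $p'+r'\leq p+r$, and equality forces all inserted terms to be $X_{k}$, so that $p'<p$. Thus the induction hypothesis applies to every factor. Assign $(p_{i},r_{i})=(0,1)$ to an argument $\Pi_{k-1}\Phi$. The exponent of the size is then
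\[
(2-r')\sigma-p's+\sum_{i=1}^{r'}\big((1-r_{i})\sigma-p_{i}s\big)=(2-r)\sigma-ps .
\]

We turn to $\mathbf F_{k}^{p,r}$. Two cases are explicit:
\[
\mathbf F_{k}^{0,2}=\Pi_{k}(\Pi_{k}\phi\otimes\Pi_{k}\phi),\qquad\mathbf F_{k}^{1,1}=\Pi_{k}(X_{>k}\otimes\Pi_{k}\phi+\Pi_{k}\phi\otimes X_{>k}).
\]
Only $X_{l}$ with $l\leq k+5$ contribute to the second, so both have the claimed size. In the remaining cases $\mathbf F_{l}^{p,r}\to0$ as $l\to\infty$. Indeed, it vanishes for large $l$ if $p\geq1$, and it has norm $O(\lambda_{l}^{-\sigma})$ on bounded inputs if $p=0$. Therefore
\begin{equation}\label{sum of increments}
\mathbf F_{k}^{p,r}=\mathbf E_{k+1}^{p,r}+\sum_{l\geq k+2}\Pi_{k}\mathbf E_{l}^{p,r}(\Pi_{k}\,\cdot).
\end{equation}

If $r\geq2$, the exponent $(2-r)\sigma-ps$ is negative, and we sum directly.

If $r=1$, then $p\geq2$. Let $\Phi$ be deterministic and independent of $x$. By translation invariance, $\E\mathbf E_{l}^{p,1}\Phi$ does not depend on $x$. Consider the substitution
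\[
\xi(t,x)\mapsto-\xi(t,-x),\qquad\phi(t,x)\mapsto-\phi(t,-x),\qquad h\mapsto-h .
\]
It preserves the law of $\xi$. Because $q$ and the cutoffs are even, it changes each stress only by $x\mapsto-x$. So $\E\mathbf E_{l}^{p,1}\Phi$ is both even and linear in $\Phi$, and it vanishes. By Lemma \ref{Lemma averaging}(b), the $l$-th term of \eqref{sum of increments} has size
\begin{equation}\label{one leg}
\lambda_{k}\lambda_{l}^{\sigma-ps-1},\qquad\text{where}\quad\sigma-ps-1\leq2\alpha-m=2\bar\theta-2<0 .
\end{equation}
The sum therefore has size $\lambda_{k}^{\sigma-ps}$.

If $r=0$, then $\E\mathbf E_{l}^{p,0}$ does not depend on $x$, and $2\sigma-ps\leq2\alpha<m\leq\frac{d+m}2$. By Lemma \ref{Lemma averaging}(a), $G_{k}\mathbf F_{k-1}^{p,0}=\sum_{l\geq k}G_{k}\mathbf E_{l}^{p,0}$ has size $\lambda_{k}^{\sigma-ps}$.

Finally, $\boldsymbol\psi_{k}^{p,r}=G_{k}\mathbf F_{k-1}^{p,r}-\cL^{-1}(h\cdot\nabla\boldsymbol\psi_{k}^{p,r-1})$, where the last term is absent if $r=0$. This has the claimed size and closes the induction.
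\end{proof}

\begin{proof}[Proof of Proposition \ref{Proposition stress}]
\emph{Step 1: pathwise bounds.} Let $\mathsf K$ have size $\mathsf s\leq\lambda_{l}^{C}$ at scale $k\leq l$, with output frequencies $\lesssim\lambda_{k}$ and time shifts at most $(\varrho/\lambda_{l})^{m}$. Split \eqref{size} into the part where $|\kappa|\leq\lambda_{l}^{\delta}$ and $\varrho^{m}\leq\lambda_{l}^{\delta}$, and the rest. Then apply a cutoff $S_{k+C}$, which leaves $\mathsf K$ unchanged. We obtain
\begin{equation}\label{pathwise}
|\mathsf K(\Phi_{1},\dots,\Phi_{r})(z)|\lesssim\mathsf s\lambda_{l}^{\delta}\int\prod_{i}|\Phi_{i}(z-w_{i})|\,\mu'(dw)+\eta_{l}(t)\prod_{i}\|\Phi_{i}\|_{\infty}.
\end{equation}
Here $\mu'$ has bounded mass, time shifts in $[0,\tau_{l}]$, and spatial shifts with bounded moments at scale $k$. The error is
\[
\eta_{l}(t)=\mathsf s\lambda_{k}^{d}\int_{\T^{d}}\int|\kappa(t,x,w)|\,1_{\{|\kappa|>\lambda_{l}^{\delta}\text{ or }\varrho^{m}>\lambda_{l}^{\delta}\}}\,\mu(dw)\,dx,
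\]
which is negligible by (ii) and Markov's inequality. If $\mathsf K$ is deterministic, we can replace $\kappa$ by $\E\kappa$ and omit the factor $\lambda_{l}^{\delta}$. A family remains negligible if we multiply it by powers of $\lambda_{l}$, sum it over $k\leq l$, or add its $L^{2}$-norm to it. We do so without changing the notation.

\emph{Step 2: proof of \eqref{F bound} and \eqref{V derivative}.} For $p\geq1$, \eqref{parameters} gives $\lambda_{k}^{\delta-ps}\leq\lambda_{k}^{(\beta-\sigma)p}\leq(\lambda_{k}^{-\sigma}U)^{p}$. By Lemma \ref{Lemma sizes} and \eqref{pathwise}, a term of $F_{k}$ of degree $p$ in $\xi$ and $r\geq1$ in $\phi$ is therefore bounded by
\begin{equation}\label{term}
C\lambda_{k}^{2\sigma}(\lambda_{k}^{-\sigma}U)^{p+r}+\eta_{k}.
\end{equation}
Since $p+r\geq2$ and $\lambda_{k}^{-\sigma}U\leq4\lambda_{k}^{-\delta}$, this is $\lesssim U^{2}+\eta_{k}$. An additional argument $h$ multiplies the main term by $\lambda_{k}^{-\sigma}\bar\mu_{k}*|h|$. For $\partial_{V}\psi_{k}$, the prefactor in \eqref{term} is $\lambda_{k}^{\sigma}$ and $p+r\geq1$. The field $A_{k,l}$ is the sum over $2\leq p\leq N$ of the $l$-th terms of \eqref{sum of increments} with $r=0$. Its derivative is the corresponding sum with $r=1$, evaluated at $(0,h)$. So the bounds on $A_{k,l}$ follow from Lemma \ref{Lemma sizes}, \eqref{one leg}, and \eqref{pathwise}.

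\emph{Step 3: proof of \eqref{psi bound}.} By \eqref{CLT} and $2\alpha<\frac{d+m}2$, we have $\|\int g(A_{k}-\E A_{k})\|_{L^{M}(\Omega)}\lesssim\|g\|_{L^{2}}$ for deterministic $g$. Also, $\divergence\E A_{k}=0$. Hence
\[
\|\nabla^{j}(Z_{k}(t,x)-Z_{k}(t',x))\|_{L^{M}(\Omega)}\lesssim\lambda_{k}^{j+5/2}|t-t'|^{1/2}.
\]
The field $\psi_{k}(0)$ has moments of order $\lambda_{k}^{\alpha}$ by Lemma \ref{Lemma sizes}. By its equation, its time increments are of order $\lambda_{k}^{C}|t-t'|^{1/2}$ in $L^{M}(\Omega)$. Kolmogorov's criterion, interpolation, and Bernstein's inequality show that $\lambda_{k}^{-7/2-\delta}\|Z_{k}\|_{C_{t}^{1/3}C_{x}^{1}}$ and $\lambda_{k}^{-\alpha-\delta}\|\psi_{k}(0)\|_{\infty}$ have bounded moments of all orders. So their excesses over $\lambda_{k}^{\delta}$ are negligible. It remains to apply \eqref{F bound} to $\psi_{k}(\phi)-\psi_{k}(0)=G_{k}(F_{k-1}(\phi)-A_{k-1})$.

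\emph{Step 4: proof of \eqref{consistency}.} Let $\phi''\triangleq\Pi_{k-1}\phi+\psi_{k}(\phi)$. By \eqref{recursion}, $\Pi_{k-1}F_{k}(\phi'')-F_{k-1}(\phi)$ has no terms of degree at most $N$. It is a finite sum of compositions as in the proof of Lemma \ref{Lemma sizes}, each of degree greater than $N$. By \eqref{term} it is
\[
\lesssim\lambda_{k}^{2\sigma-\delta N}+\eta_{k}\leq\lambda_{k}^{-3}+\eta_{k}.
\]
On the event $\{\|\eta_{k}\|_{L^{2}}\leq1\}$ we have $\|\phi''\|_{\infty}\lesssim U$. Multilinearity and \eqref{pathwise} then give
\[
|\Pi_{k-1}(F_{k}(\phi')-F_{k}(\phi''))|\lesssim U\mu_{k}*|\phi'-\phi''|+\eta_{k}.
\]
On the complementary event, we bound the left side of \eqref{consistency} by $C(\lambda_{k}^{3}+\eta_{k})$, using \eqref{F bound} and $A_{k-1}-\Pi_{k-1}A_{k}=A_{k-1,k}$. The indicator of that event is negligible, so this is absorbed into a new $\eta_{k}$.

\emph{Step 5: complex symbols.} For the symbol $q+\zeta q'$, each of the finitely many operators used above is a polynomial in $\zeta$ of bounded degree. By Lagrange interpolation it is, for $|\zeta|\leq1$, a combination with bounded coefficients of its values at finitely many real $\zeta\in[0,1]$. Adding the corresponding measures and negligible families makes \eqref{pathwise} and Step 3 uniform in $\zeta$. This completes the proof of Proposition \ref{Proposition stress}.
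\end{proof}

\end{document}
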